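\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sysh}{sysh}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\pisys}{\operatorname{sys}\!\pi}
\newcommand{\syscat}{\operatorname{cat_{sys}}}
\newcommand{\cat}{\operatorname{cat_{LS}}}
\newcommand{\cl}{\operatorname{cl}_{\mathbb R}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\G}{\mathcal G}
\newcommand{\Or}{\mathcal O}
\newcommand{\AJ}{\mathcal A}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
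\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Systolic category in all dimensions]{Systolic category and
Lusternik--Schnirelmann category in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 53C23; Secondary 55M30, 57N65}
\keywords{cup-length, essential manifolds, Lusternik--Schnirelmann
category, systole, systolic freedom}

\begin{abstract}
We prove that $\syscat M\le\cat M$ for every closed manifold~$M$, and we
compute the systolic category, as originally defined by Katz and Rudyak,
in all dimensions. More precisely, we find up to a constant factor the
least volume of a metric whose systoles exceed prescribed values. All
lower bounds for the volume by products of these systoles turn out to
follow from three families of inequalities going back to Gromov. We also
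show that the stable systolic category of an orientable manifold is its
real cup-length, and that systolic freedom over $\Z_2$ holds for all
manifolds, $\rp^3$ included.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In \cite{KR1}, M.~Katz and Y.~Rudyak introduced the systolic category
$\syscat M$ of a closed manifold. It is the greatest number of systoles
whose product bounds the volume from below for all metrics. They proved
that it equals the Lusternik--Schnirelmann category $\cat M$ in
dimensions $2$ and~$3$ (one non-orientable case was completed in
\cite{KR2}), and that one of the two equals $\dim M$ exactly when the
other does.

The inequality $\syscat M\le\cat M$ held in all their examples, and it
became known as Katz's conjecture \cite{DR}. The strongest results we
know are those of A.~Dranishnikov, Katz and Rudyak \cite{DKR}, who proved
it for orientable $4$-manifolds and bounded $\syscat M$ by
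$(\dim M+\operatorname{cd}\pi_1M)/2$. For stable systoles alone,
M.~Brunnbauer \cite{Br} treated partitions into equal parts.
Dranishnikov and Rudyak \cite{DR} identified the stable category with the
real cup-length in dimension at most~$4$, and at most~$7$ in the simply
connected case; they expected the two to differ in general. Over $\Z_2$,
systolic freedom was known in particular examples \cite{Fr,FML,FH}, and
the case of $\rp^3$ is listed as open in \cite{KR1}.

We obtain the following results, with no restriction on dimension or
fundamental group:
\begin{itemize}
\item the inequality $\syscat M\le\cat M$ always holds
(Theorem~\ref{A});
\item the least volume compatible with given lower bounds on the systoles
is comparable to an explicit maximum of monomials (Theorem~\ref{B});
\item systolic category is given by a cohomological formula, and equals
the real cup-length if $M$ is simply connected (Corollary~\ref{C});
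\item the stable systolic category of an orientable manifold is its real
cup-length (Theorem~\ref{stable});
\item a product of non-stable systoles, over $\Z$ or $\Z_q$, bounds the
volume only in the case of Gromov's inequality for essential manifolds
(Theorem~\ref{unstable}).
\end{itemize}
The papers \cite{KR2,DKR} use a variant of $\syscat$ which also admits
systoles of covering spaces. Theorem~\ref{A} is proved for that variant
too. The exact formula concerns the definition of \cite{KR1}, and we do
not compute the variant.

Several tools are borrowed. Theorem~\ref{A} uses the Kolmogorov--Ostrand
covering trick, which Dranishnikov applied to $\cat$ in \cite{Dr}.
Pullback metrics and long cells come from \cite{Ba1,BabK}, and the removal
of torsion by multiplication from \cite{KS,Br}. Our tubes are modeled on
the construction of I.~Babenko and F.~Balacheff \cite{BB}. We also use
the random codes of Calderbank, Shor and Steane \cite{CS}; the link
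between quantum codes and systolic freedom is due to M.~Freedman and his
coauthors \cite{Fr,FML}.

Throughout, $M$ is a closed connected smooth $n$-manifold. We write
$\Z_q=\Z/q\Z$, so that $\Z_0=\Z$. Statements of \cite{KR1} are numbered
as in the preprint.

\section{Systoles and systolic category}

Let $\G$ be a metric on $M$. The homotopy systole $\pisys_1$ is the least
length of a non-contractible loop. The systole $\sysh_k(\Z_q)$ is the
infimum of volumes of homologically nontrivial $k$-cycles over $\Z_q$. The
stable systole $\stsys_k$ is the least stable norm of an integral
$k$-dimensional class of infinite order. Lipschitz chains are measured by
their mass as currents, modulo $q$ where appropriate
\cite[4.2.26]{Fe1}. An infimum over the empty set is infinite. Following
\cite{KR1}, put
\begin{align*}
\sys_1&=\min\{\pisys_1,\stsys_1\},\\
\sys_k&=\min\{\sysh_k(\Z),\sysh_k(\Z_2),\stsys_k\},\qquad k\ge2.
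\end{align*}
Homology $1$-systoles are omitted since they are at least $\pisys_1$.

\begin{definition}
A partition $n=k_1+\dots+k_d$ is \emph{categorical} if there is a constant
$C$ such that all metrics on $M$ satisfy
\begin{equation}\label{ineq}
\sys_{k_1}(\G)\cdots\sys_{k_d}(\G)\le C\vol_n(\G).
\end{equation}
The largest such $d$ is $\syscat M$. In the \emph{covering variant}
\cite{KR2,DKR}, $\sys_k$ is replaced, for $k\ge2$, by the infimum of
$\stsys_k(M)$ and of the systoles $\sysh_k(\Z)$, $\sysh_k(\Z_2)$ of all
regular covers of~$M$.
\end{definition}

The partition with $d=1$ is always categorical. All these systoles are
positive, uniformly over the covers \cite[Section~6]{KR2}. We normalize
$\cat$ so that it vanishes for a point.

\section{Basic partitions and the main results}

\begin{theorem}\label{A}
Every closed manifold satisfies $\syscat M\le\cat M$. The same holds for
the covering variant.
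\end{theorem}

Let $\pi=\pi_1(M)$ and $b=b_1(M)$. Let $\AJ\colon M\to\T^b=\R^b/\Z^b$ be
the Abel--Jacobi map, and $\pi'$ the kernel of $\pi\to\Z^b$. Let $\Or$ be
the orientation system of $M$, and $R$ its module of coinvariants
under~$\pi'$. Thus $R$ is a local system on $\T^b$, and there are three
cases:
\begin{enumerate}
\item[(a)] $M$ is orientable, and $R=\Z$;
\item[(b)] some element of $\pi'$ reverses orientation, and $R=\Z_2$;
\item[(c)] neither holds, $R$ is a twisted copy of $\Z$, and
$\Or=\AJ^*R$.
\end{enumerate}
We say that $M$ satisfies $(F_j)$ if
\[
\AJ^*\colon H^j(\T^b;G)\to H^j(M;\AJ^*G)
\]
is nonzero for $G=R$ or for $G=\Z_2$. For orientable $M$ this means that
some product of $j$ classes from $H^1(M;\Z)$ is nonzero, possibly of
finite order. Let $\ell(M)$ be the largest $j<n$ satisfying $(F_j)$.

Recall that $M$ is \emph{essential} if its classifying map cannot be
deformed into the $(n-1)$-skeleton of $K(\pi,1)$
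\cite[Theorem~4.1]{KR1}.

\begin{definition}
A partition of $n$ with at least two parts is \emph{basic} if it is of one
of the following types:
\begin{enumerate}
\item[(E)] $(1,\dots,1)$, where $M$ is essential;
\item[(C)] $(k_1,\dots,k_d)$, where $M$ is orientable and some real
cohomology classes of degrees $k_1,\dots,k_d$ have nonzero product;
\item[(F)] $(1,\dots,1,n-j)$ with $j$ initial ones, where $1\le j<n$ and
$(F_j)$ holds.
\end{enumerate}
\end{definition}

Given positive numbers $s=(s_1,\dots,s_{n-1})$ and a partition
$\lambda=(k_1,\dots,k_d)$, $d\ge2$, put $s^\lambda=s_{k_1}\cdots s_{k_d}$.
Let
\[
V(s)=\inf\{\vol_n(\G)\mid \sys_k(\G)\ge s_k\text{ for all }k<n\}.
\]
Since surfaces are treated in \cite{KR1}, we assume $n\ge3$ from now on,
except in Section~\ref{secA}.

\begin{theorem}\label{B}
There is a constant $C=C(M)$ such that, for all $s$,
\[
C^{-1}\max_{\lambda\ \mathrm{basic}}s^\lambda\ \le\ V(s)\ \le\
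C\max_{\lambda\ \mathrm{basic}}s^\lambda .
\]
If there is no basic partition, then $V(s)=0$.
\end{theorem}

Let $\mu(\lambda)\in\R^{n-1}$ be the vector whose $k$-th entry is the
number of parts of $\lambda$ equal to $k$. Let $\cl$ denote real
cup-length.

\begin{corollary}\label{C}
A partition $\kappa$ with at least two parts is categorical if and only if
$\mu(\kappa)$ lies in the convex hull of the vectors $\mu(\lambda)$ with
$\lambda$ basic. Consequently
\[
\syscat M=
\begin{cases}
n&\text{if $M$ is essential,}\\
\max\{\cl M,\ \ell(M)+1\}&\text{if $M$ is inessential and orientable,}\\
\ell(M)+1&\text{otherwise.}
\end{cases}
\]
\end{corollary}

\begin{proof}
If $\mu(\kappa)$ lies in the hull, then \eqref{ineq} is a weighted
geometric mean of the inequalities for basic partitions. Otherwise there
is $x\in\R^{n-1}$ with $x\cdot\mu(\kappa)>x\cdot\mu(\lambda)$ for all basic
$\lambda$. Put $s_k=t^{x_k}$. By Theorem~\ref{B}, $V(s)/s^\kappa\to0$ as
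$t\to\infty$, so $\kappa$ is not categorical. The number of parts is a
linear function of $\mu$, so its maximum on the hull is attained at a
basic partition. By Poincar\'e duality, the longest nonzero real product
on an orientable manifold has top degree.
\end{proof}

\section{Systolic category does not exceed LS category}\label{secA}

\begin{proof}[Proof of Theorem~\ref{A}]
Put $c=\cat M$ and fix a metric $\G_0$. Let $\rho_0,\dots,\rho_c$ be a
smooth partition of unity subordinate to a cover by open sets contractible
in $M$. Cutting off the contractions, we obtain smooth maps
$H_i\colon M\times[0,1]\to M$ such that $H_i(x,0)=x$ and $H_i(\cdot,1)$ is
constant on $\{\rho_i>0\}$. Put $r_{-1}=0$ and $r_i=\rho_0+\dots+\rho_i$,
so that $r_c=1$.

Given $m\ge1$, let $\delta=1/(3m+3)$ and $\theta_l=l/(m+1)$ for
$1\le l\le m$. Choose a smooth $\chi\colon\R\to[0,1]$ with $\chi(t)=0$ for
$t\le\delta/2$, $\chi(t)=1$ for $t\ge\delta$, and $|\chi'|\le4/\delta$.
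Define
\[
f_l(x)=H_i\bigl(x,\ \chi(\theta_l-r_{i-1}(x))\,\chi(r_i(x)-\theta_l)\bigr)
\quad\text{if } r_{i-1}(x)\le\theta_l\le r_i(x).
\]
This equals $x$ whenever some $r_i(x)$ is within $\delta/2$ of $\theta_l$.
Hence $f_l$ is well defined and smooth. Scaling the second argument gives
a homotopy to the identity.

If $|r_i(x)-\theta_l|>\delta$ for $i=0,\dots,c-1$, then $f_l$ is constant
near~$x$. Each $r_i(x)$ is within $\delta$ of at most one $\theta_l$.
Therefore, \emph{at each point at most $c$ of the differentials $df_l$ are
nonzero}. It follows that
\[
\G_m:=\G_0+\sum_{l=1}^m f_l^*\G_0\ \le\
C\Bigl(\G_0+m^2\sum_{i=0}^{c-1}dr_i^2\Bigr),
\]
with $C$ independent of $m$. The last sum has rank at most $c$, so
$\vol_n(\G_m)=O(m^c)$.

Each $f_l\colon(M,\G_m)\to(M,\G_0)$ is $1$-Lipschitz. By the property in
italics, every loop or $k$-cycle $z$ satisfies
\[
\sum_{l=1}^m\vol_k(f_l(z),\G_0)\le c\,\vol_k(z,\G_m).
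\]
Each $f_l(z)$ is homotopic to $z$. The same argument applies in any cover,
after lifting the homotopies. Thus $\sys_k(\G_m)\ge(m/c)\sys_k(\G_0)$ for
every $k$, in either version of the definition. Letting $m\to\infty$ in
\eqref{ineq} gives $d\le c$.
\end{proof}

Combining this with \cite[Theorem~7.1]{KR1}, we answer
\cite[Question~7.3]{KR1}.

\begin{corollary}
Suppose $b<n$ and the typical fiber of $\AJ$ is homologically nontrivial
in the maximal free abelian cover. Then $\cat M\ge b+1$. \qed
\end{corollary}

\section{Three sources of inequalities}

A basis of $H^1(M;\Z)$ determines a product cell structure on $\T^b$, with
cells $D_I$ and dual cochains $v_I$, where $I\subset\{1,\dots,b\}$. In case
(c) we use only \emph{adapted} bases, those whose first element reduces to
$w_1(M)$. The cellular boundary with coefficients in $\Z_2$ vanishes. So
does the boundary with coefficients in $R$, except in case (c), where
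\begin{equation}\label{bdry}
\partial D_I=\pm2D_{I\setminus\{1\}}\ \text{ if }1\in I,\qquad
\partial D_I=0\ \text{ if }1\notin I.
\end{equation}
Hence $H^j(\T^b;\Z_2)$ and $H^j(\T^b;R)$ are generated by the $v_I$ with
$|I|=j$, where for $R$ in case (c) we take only those with $1\in I$.

\begin{prop}\label{lower}
Basic partitions are categorical. In particular, the lower bound of
Theorem~\ref{B} holds.
\end{prop}

\begin{proof}
For type (E) this is Gromov's inequality $\pisys_1^n\le C\vol_n$
\cite{Gr}, see \cite[Theorem~4.2]{KR1}. For type (C) it is his inequality
$\prod\stsys_{k_i}\le C\vol_n$ \cite[7.4.C]{Gr}, \cite{BanK}.

For type (F) we use the coarea argument of \cite[7.5.B]{Gr} and
\cite{IK,KR2}. The comass norm on $H^1(M;\R)$ is dual to the stable norm
\cite{Fe2}. By Mahler's transference theorem \cite{Ca}, the lattice
$H^1(M;\Z)$ has a basis represented by closed forms of norm at most
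$C(b)/\stsys_1$. In case (c), replace one basis element by a sum of
distinct basis elements to make the basis adapted; this only changes
$C(b)$.

By $(F_j)$, some generator $v_I$ has nonzero pullback to $M$. This pullback
is Poincar\'e dual to any regular fiber of the map $M\to\T^I$ obtained by
integrating the forms indexed by $I$. The fiber is thus a nontrivial cycle,
over $\Z$ if the coefficients are $\Or$, and over $\Z_2$ otherwise. The
coarea formula gives $\sys_{n-j}\le(C(b)/\stsys_1)^j\vol_n$.
\end{proof}

The \emph{torus image} of a class in $H_j(M;\Or\otimes\Z_q)$ or
$H_j(\pi;\Or\otimes\Z_q)$ is its image in $H_j(\T^b;R\otimes\Z_q)$.

\begin{lemma}\label{torus}
If $(F_j)$ fails and $u\in H^{n-j}(M;\Z_q)$, then $[M]\cap u$ has zero
torus image.
\end{lemma}

\begin{proof}
Represent the torus image by $\sum c_ID_I$. It pairs to zero with each of
the generators $v_I$ above, because $\AJ^*v_I\cup u=0$. In cases (a) and
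(b), all $c_I$ therefore vanish. In case (c), $c_I=0$ if $1\in I$, and
$c_I$ is divisible by $2$ if $1\notin I$. The cycle is then a boundary by
\eqref{bdry}.
\end{proof}

\section{Pullback metrics and long cells}

A \emph{Riemannian polyhedron} will be a finite simplicial complex with
compatible Euclidean metrics on its simplices. The two lemmas of this
section are versions of known ones \cite{Ba1,BabK,Br}.

\begin{lemma}\label{hopf}
Let $f\colon M\to P$ be a map to a connected Riemannian polyhedron,
surjective on $\pi_1$, with $\Or=f^*\mathcal L$ for a local system
$\mathcal L$. Let $z$ be a simplicial cycle representing
$f_*[M]\in H_n(P;\mathcal L)$, and let $\eps>0$. Then $M$ has a smooth
metric of volume at most $\mass(z)+\eps$ for which $f$ is homotopic to a
$1$-Lipschitz map.
\end{lemma}

\begin{proof}
Deform $f$ into the $n$-skeleton $P^{(n)}$. There the image of $[M]$
differs from $z$ by a boundary in $P$. We remove the difference by pinching
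small spheres off $M$ and mapping them to boundaries of $(n+1)$-simplices.

Inside each $n$-simplex $\sigma$ choose a smaller simplex $\sigma'$. We may
assume that $f$ is PL and that $f^{-1}(\sigma')$ consists of disjoint balls
mapped homeomorphically. Since $\Or=f^*\mathcal L$, these balls have signs,
whose sum is the coefficient $z_\sigma$.

Suppose two balls over $\sigma'$ have opposite signs. As $n\ge3$ and $f$ is
onto on $\pi_1$, we can join them by an embedded arc, missing all other
balls, whose image closes up in $\sigma'$ to a contractible loop. Thicken
the two balls and the arc to a ball $D$. The group
$\pi_n(P^{(n)},P^{(n)}\setminus\bigcup\operatorname{int}\sigma')$ is the
free $\Z[\pi_1P]$-module on the $n$-simplices, and $f|_D$ represents zero
in it. So a homotopy supported in $D$ removes both balls. Repeating this,
we are left with $|z_\sigma|$ balls over each~$\sigma'$.

Compose with a PL map, homotopic to the identity, that expands each
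$\sigma'$ onto $\sigma$ and sends the rest into $P^{(n-1)}$. The pullback
of the metric of $P$ is now a bounded, piecewise smooth, semidefinite form
of volume $\mass(z)$. Add a small multiple of a fixed smooth metric, and
interpolate to a large fixed multiple of that metric in a thin
neighborhood of the $(n-1)$-skeleton of a suitable triangulation of $M$.
This gives a smooth metric dominating the pullback, with almost the same
volume.
\end{proof}

Let $P$ be a Riemannian polyhedron and $S^{i-1}\to P$ a simplicial map,
$i\ge2$. Give the simplicial mapping cylinder the metric
$r^*\G_P+\sum dt_v^2$, where $r$ is the retraction to $P$ and the $t_v$ are
the barycentric coordinates of the new vertices. To the free end attach a
product $S^{i-1}\times[0,L]$, and then a cone with sufficiently long edges.
We say that the result $P'$ is obtained by attaching an \emph{$i$-cell of
length $L$}. The complement of the cone has a $1$-Lipschitz retraction
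onto~$P$.

\begin{lemma}\label{long}
{\rm(i)} If $L\ge1$ and all loops shorter than $1$ in $P$ are contractible,
then the same is true in $P'$.

{\rm(ii)} Let $2\le k<i$ and $q\ge0$. Every $k$-cycle $z$ of $P'$ over
$\Z_q$ is homologous to a cycle in $P$ of mass at most $(1+C/L)\mass(z)$,
where $C$ does not depend on $L$ or $z$.
\end{lemma}

\begin{proof}
A loop shorter than $1$ either misses the cone or lies in the ball formed
by the cone and the product. This proves (i).

For (ii), some slice of $z$ by $S^{i-1}\times\{t\}$ has mass at most
$\mass(z)/L$. The slice is a cycle of dimension strictly between $0$ and
$i-1$. By the deformation theorem \cite[4.2.9, 4.2.26]{Fe1}, it bounds in
that sphere a chain of mass at most $C\mass(z)/L$. Replace the part of $z$
beyond the slice by this chain. The change is a cycle in a ball. Now
retract to $P$.
\end{proof}

\section{Codes}

\begin{definition}
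Let $q$ be a prime power. A \emph{$q$-code} consists of a finite set $E$
with weights $\omega(e)>0$, a quotient $A$ of the free $\Z_q$-module on
$E$, and an element $a\in A$, such that
\begin{equation}\label{dist}
\lambda a=\sum c_ee,\quad 0\ne\lambda\in\Z_q
\qquad\Longrightarrow\qquad \sum_{c_e\ne0}\omega(e)\ge1 .
\end{equation}
The \emph{trivial} $q$-code has $A=\Z_q$, $E=\{a\}$ and $\omega(a)=1$. The
\emph{$0$-code of order $N$} has $A=\Z$, a single generator $e$ of weight
$1/N$, and $a=Ne$.
\end{definition}

The \emph{amalgam} of two $q$-codes, $q>0$, has generators $E_1\sqcup E_2$
and module $(A_1\oplus A_2)/\langle a_1-a_2\rangle$, with $a=a_1=a_2$. It
is again a $q$-code. Indeed, if $\lambda a=x_1+x_2$ with $x_i\in A_i$, then
$x_i=\lambda_ia_i$ with $\lambda_1+\lambda_2=\lambda$, and some
$\lambda_i$ is nonzero. Amalgams let us combine finitely many codes built
for different purposes.

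\begin{lemma}[cf.\ \cite{CS}]\label{css}
Given prime powers $q,q'$ and $\eta>0$, there are a $q$-code and a
$q'$-code in which $a\otimes a'=\sum_i e_i\otimes e_i'$, where the
$e_i,e'_i$ are generators and $\sum_i\omega(e_i)\omega(e_i')\le\eta$.
\end{lemma}

\begin{proof}
If $q,q'$ are coprime, the tensor product vanishes. Otherwise they are
powers of one prime $p$; let $Q$ be the larger. Put $m=2h+1$. Take a
uniformly random basis $f_0,\dots,f_{2h}$ of $\Z_p^m$, with dual basis
$f^0,\dots,f^{2h}$. Each of the subspaces
\[
\langle f_0,f_1,\dots,f_h\rangle,\qquad
\langle f^0,f^{h+1},\dots,f^{2h}\rangle
\]
contains a given nonzero vector with probability less than $p^{-h}$. The
number of vectors with at most $m/20$ nonzero coordinates is at most
$2^{0.3m}p^{m/20}$, which is less than $p^h/2$ for large $h$. So we can
choose the basis so that neither subspace contains such a nonzero vector.

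Lift it to a basis of $\Z_Q^m$, and take the dual basis there. Put
\[
A=\Z_q^m/\langle f_1,\dots,f_h\rangle,\quad a=f_0,\qquad
A'=\Z_{q'}^m/\langle f^{h+1},\dots,f^{2h}\rangle,\quad a'=f^0,
\]
with the standard generators, each of weight $20/m$. A nonzero vector of
$\langle f_0,\dots,f_h\rangle\subset\Z_q^m$ has the form $p^iy$, where
$p^i<q$ and $y$ lies in the same span and is nonzero modulo $p$. Its
support contains that of $y\bmod p$. This proves \eqref{dist} for $A$, and
likewise for $A'$. Finally,
$\sum e_i\otimes e'_i=\sum f_i\otimes f^i=a\otimes a'$ in $A\otimes A'$,
and the total weight is $400/m$.
\end{proof}

\begin{lemma}\label{EM}
Given a $q$-code, $q\ge0$, and $2\le k<n$, there is a Riemannian polyhedron
$Y$ with the following properties. It is the $n$-skeleton of a $K(A,k)$
whose $k$-skeleton is a wedge of $k$-spheres indexed by $E$, of volumes
$2\omega(e)$. Every $k$-cycle over $\Z_q$ in the class $\lambda a$, where
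$0\ne\lambda\in\Z_q$, has mass at least $1$ if $q>0$, and at least
$|\lambda|$ if $q=0$.
\end{lemma}

\begin{proof}
Start with the wedge. Only finitely many further cells are needed, since
homotopy groups of finite simply connected complexes are finitely
generated. Attach them one at a time, so long that the product of the
factors in Lemma~\ref{long}(ii) is less than $2$. Any $k$-cycle is then
homologous to a cycle in the wedge of at most twice the mass. Apply
\eqref{dist}, or the definition of the $0$-code.
\end{proof}

The cells of $Y$ are carried by simplicial chains, so we may regard its
cellular chains as simplicial ones.

\section{Volume and the diagonal}

We now show that only cup products contribute to the volume. Fix the
following data:
\begin{itemize}
\item a map $\beta\colon M\to B$ to a connected Riemannian polyhedron,
surjective on $\pi_1$, such that $\Or$ is pulled back from a local system
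on $B$, also denoted $\Or$;
\item a finite ordered family of classes $u_t\in H^{k_t}(M;\Z_{q_t})$, with
$2\le k_t<n$ and $q_t$ zero or a prime power;
\item a $q_t$-code $(E_t,\omega,A_t,a_t)$ for each $t$.
\end{itemize}
Let $\bt=(t_1\le\dots\le t_r)$, $r\ge0$, be a sequence with
$j=n-\sum k_{t_i}\ge0$. Put $A_\bt=A_{t_1}\otimes\dots\otimes A_{t_r}$, and
let
\[
\tau_\bt\in H_j(B;\Or\otimes A_\bt)
\]
be the image of $[M]\cap(u_{t_1}\cup\dots\cup u_{t_r})$ under $\beta$ and
the coefficient map $1\mapsto a_{t_1}\otimes\dots\otimes a_{t_r}$. Define
$\|\tau_\bt\|$ as the infimum of
\[
\sum|y_{\sigma,e_1,\dots,e_r}|\,\vol_j(\sigma)\,\omega(e_1)\cdots\omega(e_r)
\]
over all chains $y\in C_j(B;\Or)\otimes\Z^{E_{t_1}}\otimes\dots\otimes
\Z^{E_{t_r}}$ that project to a cycle representing $\tau_\bt$.

\begin{prop}\label{diag}
For any positive numbers $s_1$, $S_t$ and $\eps$, there is a metric on $M$
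such that:
\begin{enumerate}
\item $\beta$ is homotopic to a $(1/s_1)$-Lipschitz map;
\item every $k_t$-cycle $c$ over $\Z_{q_t}$ with $\langle u_t,c\rangle\ne0$
has mass at least $S_t$, and at least $S_t|\langle u_t,c\rangle|$ if
$q_t=0$;
\item $\vol_n\le\eps+\sum_\bt 2^r s_1^{\,j}\,S_{t_1}\cdots S_{t_r}
\|\tau_\bt\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y_t$ be given by Lemma~\ref{EM}, and let $\varphi_t\colon M\to Y_t$
classify the image of $u_t$ under $1\mapsto a_t$. Triangulate $M$, with
ordered vertices, so that $\beta$ may be taken simplicial, and take the
$\varphi_t$ cellular. For $m\ge1$ consider
\[
\Phi\colon M\to P=B\times\prod_tY_t^m,
\]
whose components are $\beta$ and $m$ copies of each $\varphi_t$. It is onto
on $\pi_1$. Give $P$ the product metric, after multiplying lengths in $B$
by $s_1$ and lengths in $Y_t$ by $(S_t/m)^{1/k_t}$.

Let $\bar C(Y_t)$ be the subcomplex of cellular chains of positive degree.
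The cellular chain complex of $P$ is a direct sum, over all sets $I$ of
$Y$-factors. If the factors in $I$ have indices $\bt=(t_1,\dots,t_r)$, the
corresponding summand is
\[
C_*(B;\Or)\otimes F_\bt,\qquad
F_\bt=\bar C(Y_{t_1})\otimes\dots\otimes\bar C(Y_{t_r}).
\]
Represent $\Phi_*[M]$ by the iterated Alexander--Whitney formula, which
cuts each simplex into consecutive faces, one for each factor. The factors
outside $I$ receive $0$-dimensional faces. Hence the $I$-component is a
cycle $z_\bt$ which depends only on $\bt$, and not on $I$ or $m$. There are
at most $m^r$ sets $I$ of type $\bt$.

The complex $F_\bt$ begins in degree $k=\sum k_{t_i}$, and
$H_k(F_\bt)=A_\bt$. In particular $z_\bt=0$ if $k>n$. Call the component of
$z_\bt$ in $C_j(B;\Or)\otimes(F_\bt)_k$ its \emph{leading part}. By the
simplicial formulas for cup and cap products, the leading part projects to
a cycle representing $\pm\tau_\bt$.

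Let $y$ be any other chain projecting to a cycle in that class. It differs
from the leading part by $(\partial\otimes1)x+(1\otimes\partial)x'$, where
\[
x\in C_{j+1}(B;\Or)\otimes(F_\bt)_k,\qquad
x'\in C_j(B;\Or)\otimes(F_\bt)_{k+1}.
\]
Then $z_\bt+\partial(x\pm x')$ has leading part $y$. Choose $y$ so that it
almost realizes $\|\tau_\bt\|$, and make this change in every summand of
type $\bt$. These choices do not depend on $m$.

In each summand the mass of the leading part is at most
\[
m^{-r}\,2^rs_1^{\,j}S_{t_1}\cdots S_{t_r}(\|\tau_\bt\|+\eps'),
\]
with $\eps'$ as small as we please. Every other term contains a cell of
some $Y_{t_i}$ of dimension greater than $k_{t_i}$, so its mass is
$O(m^{-r-1/n})$. Sum over $I$, take $m$ large, and apply
Lemma~\ref{hopf}. We obtain a metric satisfying (3) and a $1$-Lipschitz map
$f$ homotopic to $\Phi$. This gives (1).

For (2), let $f_1,\dots,f_m$ be the components of $f$ in the copies of
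$Y_t$. If $G_1,\dots,G_m$ are positive semidefinite $k\times k$ matrices and
$k\ge2$, Minkowski's determinant inequality gives
\[
\det\Bigl(\sum G_i\Bigr)^{1/2}\ge
\Bigl(\sum(\det G_i)^{1/k}\Bigr)^{k/2}\ge\sum(\det G_i)^{1/2}.
\]
Hence $\mass(c)\ge\sum_i\mass(f_i(c))$. Each $f_i(c)$ represents
$\langle u_t,c\rangle a_t$. By Lemma~\ref{EM}, its mass is at least
$S_t/m$, and at least $|\langle u_t,c\rangle|S_t/m$ if $q_t=0$.
\end{proof}

\section{Tubes over graphs of large girth}

Let $E\pi$ be Milnor's infinite join of copies of $\pi$, and put
$X=E\pi/\pi=K(\pi,1)$. The \emph{color} of a vertex is the index of the
copy containing it. The vertices of a simplex have distinct colors, which
order them, and $X$ has exactly one vertex of each color. Sending each
vertex to its image in $\Z^b$ and extending affinely, we get a map
$E\pi\to\R^b$, which descends to $p\colon X\to\T^b$.

Let $j\ge1$. A \emph{pair} $(\sigma,\sigma')$ consists of two $j$-simplices
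of $E\pi$ with the same image in $E\Z^b$. They have the same colors and the
same affine map to $\R^b$. Write $x,x'$ for the elements
$\sigma\otimes1$, $\sigma'\otimes1$ of
$C_j(X;\Or)=C_j(E\pi)\otimes_\pi\Or$.

\begin{lemma}\label{pairs}
Let $q\ge0$. A class in $H_j(\pi;\Or\otimes\Z_q)$ with zero torus image is
represented by a cycle $\sum_{i=1}^h(x_i-x_i')$, for suitable pairs
$(\sigma_i,\sigma_i')$.
\end{lemma}

\begin{proof}
The chain map
\[
C_*(E\pi)\otimes_\pi(\Or\otimes\Z_q)\to
C_*(E\Z^b)\otimes_{\Z^b}(R\otimes\Z_q)
\]
is onto, so the class has a representative in its kernel. By right
exactness of the tensor product, the kernel is spanned by the differences
$x-x'$. Pairs may be repeated and reversed.
\end{proof}

\begin{lemma}\label{tubes}
Fix a finite set of pairs. There is a constant $C$ with the following
property. Let $\Gamma$ be a finite directed graph, of girth at least $L$ as
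an undirected graph, whose edges $e$ are labeled by pairs
$(\sigma_e,\sigma'_e)$ from this set. Then there are a Riemannian
polyhedron $(Q,\G_Q)$, a map $f\colon Q\to X$, a PL map
$\psi\colon Q\to\T^b$ homotopic to $pf$, and chains
$\Theta_e\in C_j(Q;f^*\Or)$ such that:
\begin{enumerate}
\item all loops shorter than $1$ in $Q$ are contractible;
\item $\Theta_e$ has mass at most $C/L$ in the metric
$\G_Q+\psi^*\G_{\T^b}$;
\item if elements $c_e$ of an abelian group are such that
\[
z_v=\sum_{e\ \mathrm{from}\ v}x_e\otimes c_e-
\sum_{e\ \mathrm{to}\ v}x'_e\otimes c_e
\]
is a cycle for every vertex $v$, then $\sum\Theta_e\otimes c_e$ is a cycle,
and $f$ takes its class to $\sum_v[z_v]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W\subset X$ be the union of the images of the simplices in the given
pairs. Take a copy $W_v$ of $W$ for every vertex $v$. For each edge $e$
from $v$ to $w$, attach a prism $\Delta^j\times[0,1/L]$, gluing its ends to
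$\sigma_e$ in $W_v$ and to $\sigma'_e$ in $W_w$, respecting colors. Call
the result $\widehat Q$. Map it to $X$ by the inclusion on each $W_v$, and
on each prism by the projection of a homotopy from $\sigma_e$ to
$\sigma'_e$ in the contractible space $E\pi$.

Let $Q\subset\widehat Q$ be the union of the $(j-1)$-skeleta of the $W_v$
and the \emph{tubes} $\partial\Delta^j\times[0,1/L]$. Let $\Theta_e$ be the
tube of $e$, with the sign for which the prism is a homology between
$\Theta_e$ and $x_e-x'_e$. This proves (3).

Define $\psi$ to be $p$ on the skeleta, and to be independent of the
interval coordinate on the tubes. This is consistent, since $\sigma_e$ and
$\sigma_e'$ have the same map to $\R^b$. Straight lines in $\R^b$ give a
homotopy from $\psi$ to $pf$.

Suppose $W$ uses $\nu$ colors, with barycentric coordinates
$t_1,\dots,t_\nu$. These are functions on $Q$. Let $\G_Q$ be
$\nu^2\sum dt_i^2$ on the skeleta and the corresponding product metric on
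the tubes. In the metric $\G_Q+\psi^*\G_{\T^b}$, each tube is the product
of one of finitely many fixed cross-sections with an interval of length
$1/L$. This proves (2).

At the initial point of a loop, some $t_i$ is at least $1/\nu$. If the loop
is shorter than $1$, it stays in $\{t_i>0\}$. This set deforms linearly
onto $\{t_i=1\}$, by a retraction that does not increase lengths. The
latter set is a subgraph of $\Gamma$ with edges of length $1/L$, so it has
no cycle shorter than $1$. This proves (1).
\end{proof}

From now on, masses in $Q$ are taken in the metric of (2). The next lemma
combines the tubes with Erd\H{o}s's deletion method \cite{Er}.

\begin{lemma}\label{random}
Let $q$ be a prime power, and let $\alpha\in H_j(\pi;\Or\otimes\Z_q)$ have
zero torus image. For every $\eta>0$ there are a polyhedron $Q$ as above
and a $q$-code, whose generators include the edges of $\Gamma$, such that
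$\sum\Theta_e\otimes e$ is a cycle representing $\alpha\otimes a$ and
$\sum\omega(e)\mass(\Theta_e)\le\eta$.
\end{lemma}

\begin{proof}
Represent $\alpha$ by $z=\sum_{i=1}^h(x_i-x'_i)$, with $h\ge1$. Use the
$2h$ labels $(\sigma_i,\sigma'_i)$ and $(\sigma'_i,\sigma'_i)$. Let
$U=C_j(W;\Or\otimes\Z_q)$, a finite free $\Z_q$-module. Fix an integer
$K\ge8h$ with $\exp(K/(16h))\ge2|U|$, and then choose $L$ with
$KC/L\le\eta$.

Take $D$ vertices and $KD$ independent random edges, each with uniformly
chosen source, target and label. An \emph{assignment} is a family of
functionals $\xi_v\in\Hom(U,\Z_q)$ with $\xi_v(z)\ne0$ for every vertex
$v$. It \emph{violates} an edge $e$ from $v$ to $w$ if
$\xi_v(x_e)\ne\xi_w(x'_e)$.

Fix an assignment and vertices $v,w$. For some $i$ we have
$\xi_v(x_i)\ne\xi_v(x'_i)$, and one of these two values differs from
$\xi_w(x'_i)$. So each edge is violated with probability at least $1/(2h)$.
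By Chernoff's bound, fewer than $KD/(4h)$ edges are violated with
probability at most $\exp(-KD/(16h))$. There are at most $|U|^D$
assignments. Hence, with probability at least $1-2^{-D}$, every assignment
violates at least $2D$ edges.

The expected number of cycles of length $i$ is at most $(2K)^i$,
independently of $D$. For large $D$ we may therefore also assume that there
are at most $D$ cycles shorter than $L$. Delete an edge from each. The
resulting graph $\Gamma$ has girth at least $L$ and at most $KD$ edges, and
every assignment violates at least $D$ of them.

Let $A$ be the $\Z_q$-module generated by the edges, with weight $1/D$, and
by symbols $a_v$ and $a$, with weight $1$. The relations are $a=\sum a_v$
and the coordinates of the equations
\[
\sum_{e\ \mathrm{from}\ v}x_e\otimes e-\sum_{e\ \mathrm{to}\ v}x'_e\otimes e
=z\otimes a_v\qquad\text{in }U\otimes A .
\]
By Lemma~\ref{tubes}(3), $\sum\Theta_e\otimes e$ is a cycle representing
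$\alpha\otimes a$. Its weighted mass is at most $KC/L\le\eta$.

It remains to check \eqref{dist}. An expression for $\lambda a$ of weight
less than $1$ has the form $\sum c_ee$, involving only edges, and fewer
than $D$ of them. Write $\lambda a-\sum c_ee$ as a combination of the
relations. The multipliers of the equation at $v$ form a functional
$\xi_v$. Comparing the coefficients of $a$, $a_v$ and $e$, we find
\[
\xi_v(z)=\lambda,\qquad c_e=\xi_v(x_e)-\xi_w(x'_e)
\quad\text{for $e$ from $v$ to $w$}.
\]
If $\lambda\ne0$, this is an assignment violating fewer than $D$ edges, a
contradiction.
\end{proof}

\section{There are no other inequalities}\label{main}

We prove the upper bound of Theorem~\ref{B}.

\subsection*{The classes}
Let $\mathcal Q$ be a finite set of prime powers containing $2$ and the
orders of the primary cyclic summands of $H_*(M;\Z)$. For each $2\le k<n$,
take as the $u_t$ some \emph{integral} classes forming a basis of
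$H^k(M;\Z)$ modulo torsion, together with all \emph{modular} classes in
$H^k(M;\Z_q)$, $q\in\mathcal Q$. Put $S_t=s_{k_t}$.

An integral homology class of infinite order pairs nontrivially with an
integral $u_t$. A nonzero torsion class pairs nontrivially with a modular
one. So does a nonzero class of $H_k(M;\Z_q)$, $q\in\mathcal Q$, since
$\Z_q$ is self-injective. Thus Proposition~\ref{diag}(2) will give
\begin{equation}\label{big}
\sys_k\ge s_k,\qquad \sysh_k(\Z_q)\ge s_k
\qquad(2\le k<n,\ q\in\mathcal Q).
\end{equation}

\subsection*{The base}
Fix a piecewise Euclidean metric on $M$ in which all loops shorter than $1$
are contractible, a classifying map $M\to X$, and a PL Abel--Jacobi map
$\psi$. Below we shall choose finitely many polyhedra $Q$ from
Lemma~\ref{tubes}. Join each of their components to $M$ by an arc of length
$1$, and extend the map to $X$ over the arcs. This map is onto on $\pi_1$,
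so it can be made a homotopy equivalence by attaching cells of dimension at
least $2$. Give them length $1$.

Since $\pi$ is finitely presented, we can stop at a finite subcomplex $B$
with $\pi_1(B)=\pi$. By compactness, we can also ensure that any prescribed
finite list of homologies, between cycles in $M$ and the $Q$'s, which hold
in $X$, hold in $B$. By Lemma~\ref{long}(i), loops shorter than $1$ in $B$
are contractible.

The maps $\psi$ extend to a PL map $B\to\T^b$, since they are homotopic to
restrictions of $B\to X\to\T^b$. Add $\psi^*\G_{\T^b}$ to the metric of
$B$, so that $\psi$ becomes $1$-Lipschitz. Let $\beta$ be the inclusion of
$M$. Then Proposition~\ref{diag}(1) gives $\pisys_1\ge s_1$ and
$\stsys_1\ge s_1$.

\subsection*{The codes}
For all integral classes we use the $0$-code of one order $N$, which will
be a common multiple of finitely many numbers specified below. For all
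classes modulo $q$ we use one $q$-code: the amalgam of the trivial code
with finitely many codes specified below.

For each $\bt$, fix a chain $c_\bt\in C_j(M;\Or)$ that reduces to a cycle
representing $\bar\tau_\bt=[M]\cap(u_{t_1}\cup\dots\cup u_{t_r})$. Then
$c_\bt\otimes a_{t_1}\otimes\dots\otimes a_{t_r}$ represents $\tau_\bt$.
Each $a_t$ is either a generator of weight $1$, or $N$ times a generator of
weight $1/N$. Therefore
\begin{equation}\label{bounded}
\|\tau_\bt\|\le\mass(c_\bt),
\end{equation}
and the right side does not depend on the choice of $B$ or of the codes.

Let $\lambda(\bt)=(1,\dots,1,k_{t_1},\dots,k_{t_r})$, with $j$ ones. Given
$\eta>0$, we now arrange that
\begin{equation}\label{small}
\|\tau_\bt\|\le\eta\quad\text{whenever $\lambda(\bt)$ is not basic.}
\end{equation}
Consider such a sequence $\bt$. There are five cases.

\smallskip
\emph{Case 1: $r=0$.} Then $M$ is inessential, so $[M]$ vanishes in
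$H_n(X;\Or)$. We require that it vanish in $B$.

\smallskip
\emph{Case 2: both integral and modular classes occur.} Make $N$ divisible
by every $q\in\mathcal Q$. For a modular $a_t$ we have
$Ne\otimes a_t=e\otimes Na_t=0$. Hence $\tau_\bt=0$.

\smallskip
\emph{Case 3: at least two modular classes occur.} Include the two codes of
Lemma~\ref{css} in the corresponding amalgams; if the moduli are equal,
both go into the same one. In $c_\bt\otimes a_{t_1}\otimes\dots\otimes
a_{t_r}$, replace the product of these two factors by the expression of
that lemma. The norm becomes as small as we wish.

\smallskip
\emph{Case 4: $r=1$ and the class is modular.} Here $1\le j<n$ and $(F_j)$
fails. By Lemma~\ref{torus}, $\bar\tau_\bt$ has zero torus image. Apply
Lemma~\ref{random} to its image in $X$. Include the resulting code in the
amalgam and the resulting $Q$ in $B$, and require that
$\sum\Theta_e\otimes e$ represent $\tau_\bt$ in~$B$.

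\smallskip
\emph{Case 5: $r\ge1$ and all classes are integral.} If $M$ is orientable,
the torus image of $\bar\tau_\bt$ vanishes. Otherwise it would pair
nontrivially with a product of $j$ classes of degree one, and
$\lambda(\bt)$ would be of type (C). If $M$ is not orientable, then
$H_*(\T^b;R)$ is annihilated by $2$. So $2\bar\tau_\bt$ always has zero
torus image. If $j=0$, this means that $2\bar\tau_\bt=0$, and it suffices
to take $N$ even.

If $j\ge1$, represent $2\bar\tau_\bt$ in $X$ by $h$ pairs, as in
Lemma~\ref{pairs}, and use them to label a wedge of $h$ circles. Free
groups are residually finite, so this wedge has a finite cover $\Gamma$ of
girth at least $L$. Let $D$ be its degree. Apply Lemma~\ref{tubes} with all
$c_e=1$. The cycle $\sum\Theta_e$ has mass at most $DhC/L$ and represents
$2D\bar\tau_\bt$ in $X$; we require the same in $B$. Make $N$ divisible by
$2D$. Since $\tau_\bt=N^r\bar\tau_\bt\otimes e\otimes\dots\otimes e$, we get
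\[
\|\tau_\bt\|\le N^{-r}\cdot\frac{N^r}{2D}\cdot\frac{DhC}{L}
=\frac{hC}{2L},
\]
which is at most $\eta$ for large $L$.

\smallskip
These are finitely many requirements. None is spoiled by enlarging $B$,
enlarging an amalgam, or replacing $N$ by a multiple. So \eqref{small} can
be achieved for all $\bt$ at once.

Now Proposition~\ref{diag}, with \eqref{bounded} and \eqref{small}, gives
\[
V(s)\le\eps+\sum_{\lambda(\bt)\ \mathrm{basic}}
2^r\mass(c_\bt)\,s^{\lambda(\bt)}
+\eta\sum_\bt2^rs^{\lambda(\bt)}.
\]
Letting $\eps$ and $\eta$ tend to zero completes the proof of
Theorem~\ref{B}. \qed

\section{Stable and non-stable systoles taken separately}

The \emph{stable systolic category} is defined by using $\stsys_k$ in place
of $\sys_k$ in \eqref{ineq}.

\begin{theorem}\label{stable}
Let $M$ be orientable. If $\sys_k$ is replaced by $\stsys_k$, then
Theorem~\ref{B} and the convex hull criterion of Corollary~\ref{C} hold
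with only the partitions of type {\rm(C)}. In particular, the stable
systolic category of $M$ equals $\cl M$.
\end{theorem}

\begin{proof}
The lower bound is Gromov's. For the upper bound, apply
Proposition~\ref{diag} with $B=\T^b$ and $\beta=\AJ$, using only the
integral classes of Section~\ref{main} and $N=1$. The class
$\tau_\bt\in H_j(\T^b;\Z)$ vanishes unless $\lambda(\bt)$ is of type (C).
The proof of Corollary~\ref{C} now applies unchanged.
\end{proof}

Over $\Z$, freedom results of the following kind are due to Babenko, Katz
and Suciu \cite{BabK,KS,Ba2}. Here torsion coefficients are allowed as
well.

\begin{theorem}\label{unstable}
Fix finitely many coefficient rings $\Z_q$, with $q=0$ or $q\ge2$. Consider
the metrics with $\pisys_1\ge s_1$ and $\sysh_k(\Z_q)\ge s_k$ for all
$2\le k<n$ and all the given $q$. The infimum of their volumes is zero if
$M$ is inessential. If $M$ is essential, it lies between $C^{-1}s_1^n$ and
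$Cs_1^n$, where $C=C(M)$.

In particular, if $1<d<n$, then no inequality
\[
\sysh_{k_1}(\Z_q)\cdots\sysh_{k_d}(\Z_q)\le C\vol_n,
\qquad k_1+\dots+k_d=n,
\]
holds for all metrics on $M$.
\end{theorem}

\begin{proof}
The lower bound is again Gromov's. For the upper bound, repeat
Section~\ref{main} with $\Z^b$ replaced by the trivial group and $\T^b$ by
a point. Every class of positive degree now has zero torus image. So
Cases~1--5 make all $\tau_\bt$ small, with two exceptions: $r=0$ when $M$
is essential, and $j=0$ when all the classes are integral.

Include in $\mathcal Q$ the primary factors of the given moduli, and also a
large prime $p$. Put $S_t=s_{k_t}/p$ for the integral classes, and keep
$S_t=s_{k_t}$ for the modular ones. An integral $k$-cycle of infinite order
pairs nontrivially with an integral $u_t$. If the pairing is divisible by
$p$, the mass is at least $pS_t=s_k$. If not, the cycle is detected modulo
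$p$, and its mass is again at least $s_k$. Torsion classes and cycles
modulo $q$ are handled as in \eqref{big}.

The first exception contributes at most $Cs_1^n$ to the volume. The second
contributes $O(1/p)$, because its bound \eqref{bounded} does not depend on
$\mathcal Q$. Let $p\to\infty$. For the last assertion, take $s_1=1$ and let
the other $s_k$ tend to infinity.
\end{proof}

\section{Examples and a question}

\begin{example}
By Theorem~\ref{unstable}, $\rp^3$ is $(1,2)$-systolically free over
$\Z_2$, which settles the problem in \cite[Example~2.4]{KR1}. Likewise
$\mathbb{CP}^2$ is $(2,2)$-systolically free over $\Z_2$. There is no
conflict with the almost-rigidity theorem of \cite{ABG}, which assumes
bounded local geometry and has the exponent $1+\eps$ on the volume.
\end{example}

\begin{example}
For $k\ge2$, the manifold $\rp^2\times S^k$ is inessential and
non-orientable, with $b_1=0$. Hence
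\[
\syscat(\rp^2\times S^k)=1,\qquad\text{while}\qquad
\cat(\rp^2\times S^k)=3 .
\]
So the two categories already differ in dimension $4$. The inequality
conjectured in \cite[Example~7.4]{KR1} fails, and the $\Z_2$-cup-length is
not a lower bound for $\syscat$, cf.\ \cite[Section~9]{KR1}. Also,
$M=\rp^2\times S^2$ satisfies $\syscat(M\times S^k)=\syscat M$ for $k\ge2$,
as asked in \cite[Question~2.6]{KR1}.
\end{example}

\begin{example}
Smale's simply connected rational homology $5$-spheres $M_k$ have systolic
category $1$ and LS category $2$. By Theorem~\ref{unstable}, the inequality
over $\Z_k$ proposed in \cite[Example~8.4]{KR1} fails as well.
\end{example}

\begin{example}
The convex hull in Corollary~\ref{C} cannot be dispensed with. On
\[
(S^2\times S^2\times S^6\times S^6)\ \#\ (S^3\times S^3\times S^5\times S^5)
\]
the partition $(2,3,5,6)$ is categorical, even for stable systoles, being
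the average of two partitions of type (C). Its length equals the
cup-length, yet classes of degrees $2$ and $3$ have zero product. This
answers negatively the question in \cite{DR} on inverting Gromov's theorem.
\end{example}

The covering variant lies between the value in Corollary~\ref{C} and
$\cat M$. We leave its exact value open.

\begin{question}
Is the covering variant given by the formula of Corollary~\ref{C}, with
$\ell(M)$ replaced by an analogue that allows fibers in finite covers
of~$M$?
\end{question}

\end{document}
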